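# Finite-time blow-up for the repulsive Vlasov–Poisson system in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large dimension we construct nonnegative, compactly supported, $C^\infty$ data for the repulsive Vlasov–Poisson system whose solution blows up in finite time. For data of class $C^k$ it suffices that $d\ge 13k+44$. The solutions are cascades of particle accelerators, each of which assembles a smaller and faster copy of itself.

## 1. Introduction

The repulsive Vlasov–Poisson system for $f(t,x,v)\ge0$, with $x,v\in\mathbb R^d$, is
$$
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv,\qquad K(x)=\frac{x}{|S^{d-1}|\,|x|^d}. \tag{VP}
$$
The only result about (VP) that we use is the standard local theory [H]. Data in $C_c^k$, $k\ge1$, launch a unique classical solution in both time directions. This solution continues, and stays in $C^k_c$, as long as its velocity support is bounded.

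**Previous results.** All such solutions are global for $d=2$ (Ukai–Okabe [UO]), for $d=3$ (Pfaffelmoser [Pf], Lions–Perthame [LP], Schaeffer [Sc]), and for $d=4$ (Katriadakis [K]). Small localized data give global decaying solutions for all $d\ge3$ [BD, HRV, Sm]. For the *attractive* sign, Horst [H] proved blow-up when $d\ge4$ by a virial argument, which gives nothing in the repulsive case. We know of no earlier example of blow-up for (VP) in any dimension.

For $d\ge4$, Pankavich [P] proved that a bound $\|E(t)\|_\infty\lesssim t^{-a}$ with $a>\frac{d^2-d-4}{d^2-2d-2}$ implies sharp decay and scattering. This threshold decreases with $d$, and he suggested that all smooth solutions might scatter, especially in high dimension. We show that in high dimension they need not even exist globally.

**Theorem 1.** *There is $d_0$ such that for every $d\ge d_0$ some $0\le f_0\in C_c^\infty(\mathbb R^{2d})$ launches a solution of (VP) with finite maximal time $T_{\max}$. As $t\uparrow T_{\max}$,*
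$$
\|\rho(t)\|_\infty=(T_{\max}-t)^{-2+o(1)},\qquad \|E(t)\|_\infty=(T_{\max}-t)^{-3/2+o(1)}.
$$

Our proof gives the very wasteful value $d_0=10^{12}$. Finite smoothness needs far fewer dimensions.

**Theorem 2.** *Let $k\ge1$ and $d\ge13k+44$. Some $0\le f_0\in C_c^k(\mathbb R^{2d})$ launches a solution of (VP) with $T_{\max}<\infty$, with $\|\rho(t)\|_\infty=(T_{\max}-t)^{-2+o(1)}$ and $\|E(t)\|_\infty\to\infty$.*

Thus global existence for $C^1_c$ data, which holds for $d\le4$, fails for every $d\ge57$. We do not settle $5\le d\le56$, and we make no claim about stability of the blow-up.

The rescaling $\delta^{d-4}f(\delta^{-2}t,\delta^{-1}x,\delta v)$ makes the mass, energy, $C^1$ norm and lifespan arbitrarily small. The rescaling $\delta^{-d}f(t,x/\delta,v/\delta)$ keeps the lifespan and makes every moment small. So the threshold in the small-moment theorem [P, Theorem 1.3] cannot be independent of $f_0$. Its proof uses $\|f_0\|_\infty$ through [P, Lemma 2.4].

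**The mechanism.** A long hollow pipe of charge can produce in its interior any harmonic potential of degree at most two that is constant along its axis. Take many faint pipes drifting with different velocities of size one. Like the blades of a pair of scissors, they can cross at a point that moves arbitrarily fast. Away from that point the density is too low to disturb them. Near it, their fields add up to any prescribed affine force with zero divergence and curl.

We use this force to accelerate a light payload from speed $1$ to speed $V\gg1$ and to keep it focused. Many such accelerators deliver payloads that assemble into a faster copy of the whole apparatus. If the copy's time scale is shorter by a factor $\theta$, it needs only $\theta^{-2}V^{-d}$ times the phase-space density. Here $\theta$ is essentially a power of $V$ that does not depend on $d$. For large $d$, infinitely many generations therefore fit into regular data.

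Blow-up by a self-replicating machine was proposed by Tao [T] for fluid equations. Our focusing is the alternating-gradient principle of Courant, Livingston and Snyder [CLS]. The free-streaming bootstrap is in the spirit of [BD], and the backward construction by compactness goes back to Merle [M]. The mechanism differs from the implosions used for defocusing Schrödinger equations [MRRS]. A different multiscale beam construction gives nonuniqueness of weak solutions for $d=3$ [HWX].

## 2. Two building blocks

Constants in $\lesssim$ depend only on $d$. We write $[E]=|E|+|\nabla_xE|$. Fix the following objects:

- a unit vector $e$, and a subspace $\mathbb W\cong\mathbb R^m$ orthogonal to $e$, with $5\le m\le d-2$;
- the orthogonal projection $P$ onto $\mathbb W$, and a coordinate vector $e_0$ of $\mathbb W$;
- a smooth probability density $\eta$ on $\mathbb W$ supported in $\{|w-e_0|\le\frac12\}$;
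- a smooth even probability density $\varphi$ on $\mathbb R^d$ supported in the unit ball.

**Lemma 3 (focusing).** *For every $S\ge2$ there is a diagonal trace-free matrix function $\mathsf A(s)$, supported in $[1,S]$, of size $\lesssim1$ and total variation $\lesssim S$, such that:*

1. *the propagator of $\xi''=\mathsf A\xi$ between any two points of $[0,S+3]$ has norm $\lesssim1$;*
2. *if $\xi(0)=0$, then $\xi'(s)=0$ for $s\ge S$.*

*Proof.* Fix $0\ne\varsigma\in C_c^\infty(1,2)$ and solve $y''=-\frac12a^2\varsigma^2y$ with $y=s$ on $[0,1]$. Increase $a$ from $0$ until $y'$ first vanishes somewhere on $[0,2]$, which happens by Sturm comparison. Then $y$ is positive and concave on $(0,2]$, and $y'(2)=0$. On $(0,2]$ put
$$u_j=y'/y+a\varsigma\cos(2\pi j/d),\qquad \mathsf A_{jj}=u_j'+u_j^2 .$$
The trace is $d(y''/y+a^2\varsigma^2/2)=0$, and $\mathsf A=0$ on $(0,1]$. A solution with $\xi(0)=0$ satisfies $\xi_j'=u_j\xi_j$, so $\xi'(2)=0$.

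Next consider the monodromy matrix of $y''=b\cos(2\pi s)y$. Its trace is $2$ when $b=0$. For some $b>0$ the lowest Dirichlet eigenvalue of $-\partial_s^2+b\cos2\pi s$ on $[0,1]$ vanishes. The monodromy then has a negative eigenvalue, hence negative trace. So we can choose $b$ for which the trace is zero, and the square of the monodromy is $-I$.

Put $\mathsf A_{jj}=b\cos2\pi(s+j/d)$ on $(2,2\lfloor S/2\rfloor]$, and $\mathsf A=0$ afterwards. This matrix is trace-free. The $d$ monodromies are conjugate, so the propagator over two periods is $-I$. Both claims follow. ∎

For $p=(\mu,u)\in\mathbb R\times\mathbb R^d$ with $u\cdot e=1$, and $w\in\mathbb W$, put $\omega=u-\mu w$. Note that $\omega\cdot e=1$.

**Lemma 4 (pipes).** *Let $\epsilon>0$, and let $H$ be a harmonic polynomial of degree at most two with $H(0)=0$. There is a smooth function $g(y;p,w,H)$, linear in the pair $(\epsilon,H)$ and supported in $\{|y|\le6,\ \operatorname{dist}(y,\mathbb R\omega)\ge4\}$, such that*
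$$
\int_{\mathbb R}\int_{\mathbb W}\int_{\mathbb R^d}K(\xi+z\omega-y)\,g\,dy\,\eta(w)\,dw\,dz=\nabla_\xi\big(H(\mu\xi)\big),\qquad|\xi|\le2. \tag{1}
$$
*For $p,w$ in a bounded set, $\int g\,dy$ is comparable to $\epsilon$, and $g\ge0$ when $|H|/\epsilon$ is small enough.*

*Proof.* Write $H=H_1+H_2$ in homogeneous parts. We first find harmonic polynomials $Q_l(y)$, homogeneous of degree $l$, linear in $H_l$ and polynomial in $(p,w)$, with
$$\omega\cdot\nabla_yQ_l=0,\qquad\int Q_l\,\eta\,dw=\mu^lH_l .$$
The functions $a_1\cdot y$ and $(a_1\cdot y)(a_2\cdot y)$, with $a_1,a_2$ orthonormal, span the possible $H$. It suffices to treat a basis of this form. Choose $\alpha_1,\alpha_2\in\mathbb W$ so that all four vectors are orthonormal, and set
$$\mathsf l_i(y)=(\omega\cdot a_i)(\alpha_i\cdot y)-(\omega\cdot\alpha_i)(a_i\cdot y).$$
Both forms are constant along $\omega$. Their gradients are orthogonal, so $\mathsf l_1\mathsf l_2$ is harmonic. Differentiating in $w$,
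$$\partial_{\alpha_1}\mathsf l_1=\mu\,a_1\cdot y,\qquad\partial_{\alpha_1}\partial_{\alpha_2}(\mathsf l_1\mathsf l_2)=\mu^2(a_1\cdot y)(a_2\cdot y).$$
On polynomials in $w$ of degree at most two, each of these derivatives at $w=0$ is the $L^2(\eta)$ inner product with a fixed polynomial. Multiplying $\mathsf l_1$ and $\mathsf l_1\mathsf l_2$ by these polynomials gives $Q_1$ and $Q_2$.

Choose nonnegative $\chi\in C_c^\infty(-1,1)$ and $\psi\in C_c^\infty(4,5)$ with $\int\chi=\int s\psi(s)\,ds=1$. Let $y_\perp$ be the projection of $y$ onto $\omega^\perp$, and put
$$g=|\omega|\,\chi(y\cdot\omega/|\omega|)\,\psi(|y_\perp|)\,\big(\epsilon-(d-1)Q_1(y)-(d+1)Q_2(y)\big).$$
Integration in $z$ removes the factor $|\omega|\chi$ and leaves the Coulomb field of a density on $\omega^\perp\cong\mathbb R^{d-1}$. By separation of variables, the decaying solution of $\Delta U=\psi Q_l$ there equals $-Q_l/(d-3+2l)$ on $\{|y_\perp|<4\}$. The radial term produces no field in that region. This gives (1). The last assertions hold because $Q_1,Q_2$ are $O(|H|)$ and have zero spherical means. ∎

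## 3. The scheme

We treat two cascades together: A for Theorem 2 and B for Theorem 1. Their geometry is specified in Sections 6 and 7. Until then we use only the properties (H1)–(H3) below and Lemma 7.

### Parameters and frames

Generation $n\ge0$ has an integer gain $V=V_n$, and $L=\log V$. The integer $V_0$ is sufficiently large in terms of $d$.

| | $V_n$ | $m$ | $\beta$ | $T$ | $\hat T$ | $\epsilon$ | $h$ | $\bar\sigma$ | $\ell$ | $D$ |
|---|---|---|---|---|---|---|---|---|---|---|
| A | $V_0$ | $27$ | $L^9V^7$ | $L^{15}V^{12}$ | $V^{20}$ | $L^{-14}V^{-10}$ | $V^{-5}$ | $1$ | $VT$ | $V^3$ |
| B | $V_0+n$ | $400$ | $V^{40}$ | $V^{65}$ | $5T$ | $V^{-60}$ | $V^{-1}$ | $V$ | $LV$ | $V^{10^{-5}}$ |

Here $\beta$ is the focusing time, $T$ the acceleration time and $\epsilon$ the strength of an accelerator. Put
$$
\kappa=\frac1{LV\beta},\quad \nu=L\bar\sigma^4\epsilon,\quad r=\frac{\bar\sigma}{L^2V\ell},\quad\theta=\frac rV,\quad\Lambda=\frac L{rV},\quad G=\theta^{-2}V^{-d}.
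$$
The sign $\approx$ means equality up to constants and powers of $L$. In A we have $r\approx V^{-14}$, $\theta\approx V^{-15}$ and $\Lambda\approx V^{13}$. In B we have $r=1/(L^3V)$ and $\Lambda=L^4$.

Each generation will have $N$ accelerators, with $N\lesssim V^{135}$ in A and $N\le V^{2\cdot10^6}$ in B. For $d\ge57$ in A and $d\ge10^{12}$ in B, direct substitution gives
$$
\frac{\bar\sigma V^2}T+\frac{\bar\sigma^2V^2}{\beta^2}\lesssim\frac\epsilon L,\qquad \kappa^2+h^m+\frac VT+\Big(\frac\beta{\bar\sigma}\Big)^{2-d}\le\nu\le\frac\kappa L,\qquad\bar\sigma h^m\hat T^3\le1, \tag{2}
$$
$$
\epsilon T\nu+\bar\sigma^2VT\beta^{-3}+N\epsilon VT^2D^{1-d}\lesssim\kappa/L^2. \tag{3}
$$

A subscript $+$ refers to generation $n+1$. Each parameter in the table changes by a factor $1+O(1/V)$ from one generation to the next.

Each generation has its own coordinates, called frame $n$. For a fixed orthogonal map $O$, the frames are related by
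$$t=\theta t_+,\qquad x=rOx_++Vte,\qquad v=VOv_++Ve,\qquad f=Gf_+ .$$
This is a symmetry of (VP). Passing from frame $n+1$ to frame $n$ multiplies $\rho$ by $\theta^{-2}$, mass by $\theta^{-2}r^d$, and $|\nabla^kE|$ by $\theta^{-2}r^{1-k}$. Passing from frame $n$ to frame $n+1$ multiplies $[E]$ by at most $V^{-3}$. Unless stated otherwise we work in frame $n$.

### Channels

Let $\lambda$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$\zeta(0)=0,\qquad\dot\zeta(t)=1+(V-1)\lambda(t/T+4).$$

We call the accelerators *channels*. Channel $j$ has a *target* $(\tau_j,b_j,w_j)$, with $\tau_j\in[-5T_+,0]$. The target specifies the line $x_+=b_j+(t_+-\tau_j)w_j$ in frame $n+1$. In frame $n$ this line is $x=Vte+q_j(t)$, where
$$q_j(t)=rOb_j+V(t-t_j)Ow_j,\qquad t_j=\theta\tau_j .$$
The channel also has an *exit time* $t_j^-\in[t_j-\beta/V,t_j]$, an aperture $\sigma_j$, an active interval $I_j$, and a smooth path $\gamma_j$. Let $B_j(t)$ be the closed ball of radius $\sigma_j$ about $\gamma_j(t)$.

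One channel, denoted $*$, is the *cargo channel*. Its target is $(-5T_+,\zeta_+(-5T_+)e,e)$, and
$$t_*^-=t_*,\qquad\sigma_*=\bar\sigma,\qquad I_*=[-5T+3\beta,\,t_*-\beta].$$
All other channels have $\sigma_j=1$ and $I_j=[-5T+\beta,\,t_j-\beta]$. We require the following.

**(H1)** We have $\gamma_j\cdot e=\zeta$, $P\gamma_j=0$ and $|\dot\gamma_j|\lesssim\dot\zeta$. On $[-5T,0]$, $|\gamma_j|\lesssim VT$. The acceleration $\ddot\gamma_j$ is supported in $I_j$ and has total variation $\lesssim V/T$. For $t\ge-T$, $\gamma_j=Vte+q_j$. At $t=-5T$, $\dot\gamma_j=e$ and $|\gamma_j-\zeta e|\lesssim\ell$.

**(H2)** For $i\ne j$ and $\tau\in I_i$, we have $|\gamma_i(\tau)-\gamma_j(\tau)|\gtrsim D\sigma_i+L\sigma_j$. At each time, the balls $B_j(t)$ with $-5T\le t<t_j^-$ are pairwise disjoint.

Apply Lemma 3 with $S=(t_j-\min I_j)/\beta$, and put $A_j(t)=\beta^{-2}\mathsf A((t_j-t)/\beta)$. The force that channel $j$ should produce is
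$$\mathcal F_j(t,x)=\ddot\gamma_j(t)+A_j(t)(x-\gamma_j(t)).$$
It vanishes for $t\notin I_j$.

### Packets and beams

Channel $i$ is made of *packets* $(i,\tau)$, $\tau\in I_i$. Each packet has a *colour* $c\in\{0,\dots,\bar\sigma-1\}$, measurable in $\tau$. It consists of *beams* $(i,\tau,w)$, where $w$ ranges over
$$\mathcal L_c=(h\mathbb Z^m+chV^{-1}e_0)\cap\operatorname{supp}\eta .$$
With $\sigma=\sigma_i$, and all functions of time evaluated at $\tau$, put
$$p(\tau)=(1,\dot\gamma_i)/\dot\zeta,\qquad H_\tau(\xi)=\sigma\dot\zeta\,\ddot\gamma_i\cdot\xi+\tfrac12\sigma^2\dot\zeta^2A_i\xi\cdot\xi,\qquad y=x-\gamma_i(\tau)-(t-\tau)v .$$
The free-streaming beam is
$$
F_{i,\tau,w}(t,x,v)=\sigma^{-3}\dot\zeta(\tau)\,h^m\eta(w)\,g\big(y/\sigma;p(\tau),w,H_\tau\big)\,\kappa^{-d}\varphi\big((v-w)/\kappa\big).
$$
By (2), $|H_\tau|\lesssim\epsilon/L$, so $F_{i,\tau,w}\ge0$. Generation $n$ is
$$F_n=\sum_i\int_{I_i}\sum_wF_{i,\tau,w}\,d\tau .$$
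It is smooth and compactly supported in $(x,v)$. Channel $i$ has mass $\lesssim\epsilon VT\sigma_i^{d-3}$. Since $\theta^{-2}r^d\ll1$,
$$\text{the generations }n'\ge n\text{ have total mass}\lesssim N\epsilon VT\bar\sigma^{d-3}\text{ in frame }n. \tag{4}$$

### Itineraries

**(H3)** Each beam $(i,\tau,w)$ of generation $n+1$ has a *carrier*. This is a channel $j\ne*$ of generation $n$ with $w_j=w$ and, in frame $n+1$,
$$|\gamma_i(\tau)-b_j|+|\tau-\tau_j|\lesssim\ell .$$
The carrier's exit time is the same for all beams of the packet. It is called the packet's *release time*. In frame $n+1$ it lies in $[-\hat T_+,\tau-\beta_+/3]$.

Packets of generation $0$ are released at the initial time $-5T_0$.

A beam of generation $n'$ is meant to pass through the cargo channels of generations $0,\dots,n'-2$ and then through its carrier. From its release time to time $0$ it is called *free*. Each passage occupies the interval $[-5T,t_j^-)$ of the channel concerned, and these intervals fit end to end.

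A beam has *level $n$* at time $t$ if it is a free beam of generation $n$, or is scheduled to be in a channel of generation $n$. These two kinds of beams generate fields $E_n^{\rm f}$ and $E_n^{\rm c}$. Define
$$R_{i,\tau}(t)=\{\gamma_i(\tau)+y+(t-\tau)v:\ |y|\le7\sigma_i,\ \operatorname{dist}(v,\operatorname{supp}\eta)\le2\kappa\}.$$
On this set,
$$|Px|\ge|t-\tau|/3-7\sigma_i . \tag{5}$$
The sets $R_{i,\tau}(t)$ of the free packets of generation $n$ are the *free regions* of level $n$. Let $\Omega_n(t)$ be the union of these regions and of the balls $B_j(t)$ with $-5T\le t<t_j^-$.

## 4. Nonlinear estimates

Fix $\bar n$ and solve (VP) backward from the smooth data
$$f^{\bar n}(0)=\sum_{n\le\bar n}F_n(0),$$
with all terms expressed in frame $0$. Let $f_{i,\tau,w}$ be the transport of $F_{i,\tau,w}(0)$ by the true flow. The fields $E_n^{\rm f},E_n^{\rm c}$ are those of these transported beams, so that $E=\sum_n(E_n^{\rm f}+E_n^{\rm c})$.

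Suppose that the solution exists on $[t_0,0]$, and that for all packets and channels of generations $n\le\bar n$,
$$\int\langle t-\tau\rangle^2\sup_{R_{i,\tau}(t)}[E]\,dt\le\nu,\tag{B1}$$
$$\int\sup_{B_j(t)}[E-\mathcal F_j]\,dt\le\kappa/L.\tag{B2}$$
The first integral is over the times $t\ge t_0$ at which the packet is free. The second is over the times $t\ge t_0$ in $[-5T,t_j^-]$. Lemmas 5–7 assume (B1) and (B2), and concern times $t\ge t_0$.

**Lemma 5 (free beams).**

(a) *As a function of $(y,v)$, a free beam is supported in $\{|y|\le7\sigma_i,\ |v-w|\le2\kappa\}$ and satisfies*
$$|f_{i,\tau,w}|+|\nabla_yf_{i,\tau,w}|+\kappa|\nabla_vf_{i,\tau,w}|\lesssim\epsilon h^m\kappa^{-d}\sigma_i^{-3}\dot\zeta(\tau).$$

(b) *Everywhere, $[E_n^{\rm f}]\lesssim\bar\sigma\epsilon\big(h^m+\langle Px/\bar\sigma\rangle^{1-m}\big)$.*

(c) *Over the interval in (B2), $\int\sup_{B_j(t)}[E_n^{\rm f}-\mathcal F_j]\,dt\lesssim\kappa/L^2$.*

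*Proof.* (a) Along characteristics, $\dot y=-(t-\tau)E$ and $\dot v=E$. By (B1) and a first-exit argument, $(y,v)$ changes by $O(\nu)$. By Gronwall's inequality, the Jacobian of the flow in these variables is $I+O(\nu)$. The claim follows because $\nu\le\kappa/L$.

(b) Fix $(t,x,v)$ with $\operatorname{dist}(v,\operatorname{supp}\eta)\le2\kappa$. Suppose two packets $(i,\tau)$ and $(j,\tilde\tau)$ with the same aperture $\sigma$ both have $|y|\le7\sigma$. Their $e$-components give $|\zeta(\tau)-\zeta(\tilde\tau)|\le28\sigma$. Then (H1) gives $|\gamma_i(\tau)-\gamma_j(\tau)|\lesssim\sigma$, so $i=j$ by (H2). Thus
$$\sum_{i:\sigma_i=\sigma}\int_{I_i}\mathbf 1_{|y|\le7\sigma}\,\dot\zeta\,d\tau\lesssim\sigma. \tag{6}$$

Let $\pi$ be the projection onto $\mathbb Re\oplus\mathbb W$. The left side of (6) vanishes unless $\pi x$ is within $7\sigma$ of the curve
$$\Gamma=\{\zeta(\tau)e+(t-\tau)\pi v:\tau\in\mathbb R\}.$$
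This curve is a $4$-Lipschitz graph over $\mathbb Re$. Hence $\operatorname{dist}(\pi x,\Gamma)\gtrsim|Px-sPv|$, where $s$ depends only on $t$, $x\cdot e$ and $v\cdot e$.

Integrating $|z|^{1-d}$ over $\ker\pi$ gives $C|\pi z|^{-m}$. The convolution of this kernel with the $7\sigma$-tube about $\Gamma\subset\mathbb R^{m+1}$ is $\lesssim\sigma\langle\operatorname{dist}(\pi x,\Gamma)/\sigma\rangle^{1-m}$. Now write $v=w+\tilde v$, and use (a), (6) and $\nabla E=K*\nabla\rho$:
$$[E_n^{\rm f}]\lesssim\epsilon\sum_c\ \sup_{|\tilde v|\le2\kappa,\ s\in\mathbb R}\ h^m\sum_{w\in\mathcal L_c}\big\langle(Px-sP\tilde v-sw)/\bar\sigma\big\rangle^{1-m}.$$
The normalized lattice sum is always $O(1)$. If $|s|\le|Px|/4$, it is $\lesssim\langle Px/\bar\sigma\rangle^{1-m}$. Otherwise, the $O(1)$ lattice points nearest to $Px/s-P\tilde v$ contribute $O(h^m)$. The remaining points contribute $\lesssim(\bar\sigma/|s|)^{m-1}$, since $|w|^{1-m}$ is locally integrable on $\mathbb W$. There are $\bar\sigma$ colours, so (b) follows.

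(c) *Other channels.* Let $i\ne j$, $x\in B_j(t)$ and $\tilde x\in R_{i,\tau}(t)$. The $e$-component gives
$$|\zeta(t)-\zeta(\tau)|\lesssim|x-\tilde x|+\sigma_i+\sigma_j .$$
By (H1), $|\gamma_i(\tau)-\gamma_j(\tau)|$ obeys the same bound. Hence $|x-\tilde x|\gtrsim D\sigma_i$ by (H2). The other channels therefore contribute $\lesssim N\epsilon VT^2D^{1-d}$ to the integral.

*The channel itself.* Divide lengths and times by $\sigma=\sigma_j$. This makes the aperture $1$ and multiplies $\ddot\gamma_j,A_j$ by $\sigma,\sigma^2$. It can only increase the integral to be estimated, whose range now has length at most $5T/\sigma$.

Put $x=\gamma_j(t)+\xi$ with $|\xi|\le1$, and $z=\zeta(t)-\zeta(\tau)$. Then $|t-\tau|\le|z|$, and
$$(t-\tau,\gamma_j(t)-\gamma_j(\tau))=z\bar p,$$
where $\bar p$ is the $\zeta$-average of $p$ between $\tau$ and $t$. By (H1), $p$ is bounded and $|dp/d\zeta|\lesssim\sigma V/T$.

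Let $\bar\omega$ be the vector associated with $(\bar p,w)$. The vector from a free-streaming particle with labels $(\tau,y,w)$ to $x$ is $\xi+z\bar\omega-y$. On the support of $g$,
$$|\xi+z\bar\omega-y|\gtrsim\langle z\rangle. \tag{7}$$
For $|z|\ge14$ this follows from the $e$-component. For $|z|\le14$ the component orthogonal to $\omega$ has length at least $2$. We used only $\bar\omega\cdot e=1$ and $|\bar\omega-\omega|\le|z|/200$, so (7) persists under the interpolations below.

We make four replacements in the field of channel $j$. By (7), they change this field and its gradient by the following amounts.

- Replace the true trajectories by free streaming. Positions move by $O(\nu\langle z\rangle)$, and the error is $O(\epsilon\nu)$.
- Add the packets not yet released. They have $|z|\ge\beta/(3\sigma)$, and the error is $O(\epsilon(\beta/\sigma)^{2-d})$.
- Replace each velocity $v$ by $w$. Since $\varphi$ is even, the error is $O(\epsilon\kappa^2)$.
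- Replace $h^m\sum_w$ by $\int dw$. The summand is compactly supported, and each of its $w$-derivatives is $O(\epsilon\langle z\rangle^{1-d})$. By Poisson summation the error is $O(\epsilon h^m)$, for every colour.

By (2), the total error is $O(\epsilon\nu)$. What remains is
$$\int\mathbf 1_{I_j}(\tau)\iint K(\xi+z\bar\omega-y)\,g(y;p(\tau),w,H_\tau)\,\eta(w)\,dy\,dw\,dz .$$
If we replace $(\mathbf 1_{I_j}(\tau),\bar p,p(\tau),H_\tau)$ by $(\mathbf 1_{I_j}(t),p(t),p(t),H_t)$, this becomes exactly $\mathcal F_j$, by (1). By (7), the difference and its gradient are bounded by
$$C\int\langle z\rangle^{1-d}\Big(\epsilon|\mathbf 1_{I_j}(t)-\mathbf 1_{I_j}(\tau)|+\epsilon|z|\frac{\sigma V}T+|H_t-H_\tau|\Big)dz .$$
Since $\dot\zeta\ge1$ and $|d\dot\zeta/d\zeta|\le1$, the set $\{t:|\zeta(t)-\zeta(s)|\le|z|\}$ has length $\lesssim\langle z\rangle^2/\dot\zeta(s)$. So the time integral of the last display is
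$$\lesssim\epsilon V+\int\frac{|dH_s|}{\dot\zeta(s)}\lesssim\epsilon V+\frac{\sigma V}T+\sigma^2VT\beta^{-3}.$$
Here we used that $A_j$ has total variation $\lesssim T\beta^{-3}$ before rescaling. Now (2) and (3) give (c). ∎

For a variation of a characteristic in frame $n$, put $\|(\delta x,\delta v)\|_n=|\delta x|+V\beta|\delta v|$.

**Lemma 6 (carried beams).**

(a) *A beam scheduled to be in channel $j$ is supported in $\{|x-\gamma_j|+\beta|v-\dot\gamma_j|\le\sigma_j\}$.*

(b) *Within a channel, the linearized flow is bounded by $C$ in the norm $|\delta x|+\beta|\delta v|$. The forward linearized flow over a complete passage has norm at most $\Lambda_n$ from $\|\cdot\|_n$ to $\|\cdot\|_{n+1}$.*

(c) *Everywhere, $[E_n^{\rm c}]\le V^{-75}$ in cascade A and $[E_n^{\rm c}]\le V^{-360}$ in cascade B.*

*Proof.* (a) Follow a characteristic backward. We claim that at the exit of each channel $j$ on its itinerary,
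$$|x_+-b_j-(t_+-\tau_j)v_+|\lesssim\ell,\qquad|v_+-w_j|\le2\sigma_j\kappa_+ . \tag{8}$$
For the carrier, this follows from Lemma 5(a) and (H3).

Given (8), put $\xi=x-\gamma_j(t)$. At the exit time,
$$|\xi-(t-t_j)\dot\xi|\lesssim r\ell\le L^{-2},\qquad\beta|\dot\xi|\lesssim\sigma_j/L .$$
Moreover $\ddot\xi=A_j\xi+(E-\mathcal F_j)$. Lemma 3(1), (B2) and a first-exit argument give $|\xi|+\beta|\dot\xi|\lesssim\sigma_j/L$ throughout the passage.

By Lemma 3(2), the unperturbed value of $\dot\xi(-5T)$ depends only on the exit value of $\xi-(t-t_j)\dot\xi$. Therefore
$$|\dot\xi(-5T)|\lesssim r\ell/\beta+\kappa/L\lesssim\bar\sigma\kappa/L .$$
By (H1), at time $-5T$ we thus have $|v-e|\le\bar\sigma\kappa$ and $|x-\zeta e|\le|\gamma_j-\zeta e|+\sigma_j\lesssim\ell$. This is (8) for the preceding cargo channel. The constants do not accumulate.

(b) By (B2), $\beta\int|\nabla(E-\mathcal F_j)|\,dt\le1/V$. So in the variables $(\delta x,\beta\delta v)$, the linearized flow differs from the propagator of Lemma 3 by $O(1/V)$. This proves the first claim.

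From time $-5T$ to time $t_j$, that propagator maps $\{\delta v=0\}$ onto $\{\delta x=0\}$. Since $|t_j-t_j^-|\le\beta/V$, the variations at the two ends of the passage satisfy
$$|\delta x_{\rm out}|\lesssim V^{-1}|\delta x_{\rm in}|+\beta|\delta v_{\rm in}|,\qquad\beta|\delta v_{\rm out}|\lesssim|\delta x_{\rm in}|+\beta|\delta v_{\rm in}| .$$
The change of frame divides $|\delta x|$ by $r$ and $|\delta v|$ by $V$. The norm is therefore at most $C/(rV)\le\Lambda$.

(c) Consider a carried beam of generation $n'>n$ and level $n$, and a variation with $|\delta x|=1$ and $\delta v=0$. By (b), at the release time its $\|\cdot\|_{n'}$ norm is at most $V_n\prod_{n\le l<n'}\Lambda_l$. In frame $n'$,
$$|\delta y|+\kappa^{-1}|\delta v|\lesssim\frac{\hat T}{V\beta}\|(\delta x,\delta v)\|_{n'} .$$
Apply Lemma 5(a), and sum over beams using (6) at time $0$. In frame $n$, the carried part of generation $n'$ and its $x$-gradient are then
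$$\lesssim(\hat T/\beta)\,\epsilon h^m\kappa^{-d}(2G\Lambda)^{n'-n}.$$
The factor $2$ absorbs the variation of the parameters. Note that $G\Lambda\ll1$.

Channels $j\ne*$ carry only generation $n+1$, in a velocity volume $\lesssim\beta^{-d}$. The cargo channel carries only generations $n'\ge n+2$, in a velocity volume $\lesssim(\bar\sigma/\beta)^d$. The balls $B_j(t)$ are disjoint and lie in a ball of radius $CVT$. Hence
$$[E_n^{\rm c}]\lesssim VT\,(\hat T/\beta)\,\epsilon h^mL^d\,\theta^{-2}\Lambda\,(1+\bar\sigma^dG\Lambda).$$
The right side is $\approx V^{-76}$ in A and $\approx V^{-361}$ in B. ∎

In particular, all beams of level $n$ lie over $\Omega_n(t)$. The next lemma depends on the geometry, and is proved in Sections 6 and 7.

**Lemma 7 (decoupling).** *On $\Omega_n(t)$ we have $[E-E_n^{\rm f}]\le\epsilon\hat T^{-3}$. Also, $\operatorname{dist}(\Omega_n(t),\Omega_{n'}(t))\ge1$ in frame $n$ for all $n'\ge n+2$.*

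**Closing the bootstrap.** By Lemma 5(b), Lemma 7, (5) and (2), the left side of (B1) is
$$\lesssim\bar\sigma^4\epsilon+\bar\sigma\epsilon h^m\hat T^3+\epsilon\lesssim\nu/L .$$
By Lemmas 5(c) and 7, the left side of (B2) is $\lesssim\kappa/L^2$. So both assumptions improve by a factor $C/L$.

For fixed $\bar n$, the left sides vanish at $t_0=0$ and are continuous in $t_0$, uniformly over packets. Lemmas 5(a) and 6(a) bound the velocity support. Hence **$f^{\bar n}$ exists on $[-5T_0,0]$, and Lemmas 5–7 hold there, uniformly in $\bar n$.**

## 5. Regularity and blow-up

In this section $\operatorname{poly}(n)$ denotes any bound $C(1+n)^a$, where $C$ and $a$ may depend on $d$, $V_0$ and the order of differentiation, but not on $\bar n$. All parameters of generation $n$, and their inverses, are at most $\operatorname{poly}(n)$.

Let $\mathcal N_k(n)$ be the supremum over $(t,x,v)$ of $\sum\int|\nabla_{x,v}^kf_{i,\tau,w}|\,d\tau$, where the sum and integral run over the beams of level $n$ at time $t$. Let $\mathcal E_k(n)=\sup_t\sup_{\Omega_n(t)}|\nabla^kE|$. Both are measured in frame $n$, for $n\le\bar n$.

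**Proposition 8.** *If $\limsup_nG_n\Lambda_n^{k_*}<1$, then $\mathcal N_k(n)\le\operatorname{poly}(n)$ for all $k\le k_*$.*

*Proof.* Fix a characteristic in a beam of generation $n'$. For $t\le s$, write the flow $\Phi_{t\to s}$ in the frames given by the beam's levels at times $t$ and $s$. Let $\Pi(t,s)\ge1$ be the product of the $\Lambda_l$ over the levels $l$ that it leaves between these times. By Lemma 6(b) and the proof of Lemma 5(a),
$$|D\Phi_{t\to s}|\le\operatorname{poly}(n')\,\Pi(t,s).$$
For $k\le k_*$ we have $\prod_{n\le l<n'}G_l\Lambda_l^k\le Cc^{n'-n}$ for some $c<1$. Since $f_{i,\tau,w}(t)=F_{i,\tau,w}(0)\circ\Phi_{t\to0}$, the cases $k=0,1$ follow.

Let $k\ge2$. Assume polynomial bounds on $\mathcal N_l$ for $l<k$, and on $\mathcal E_l$ for $2\le l<k$. By variation of constants, $D^k\Phi_{t\to s}$ is a sum of integrals over $u\in[t,s]$ of terms bounded by
$$|D\Phi_{u\to s}|\,|\nabla^lE|\prod_{i=1}^l|D^{k_i}\Phi_{t\to u}|,\qquad l\ge2,\quad k_i\ge1,\quad\sum k_i=k .$$
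Each level lasts at most $\hat T$ in its own frame, and $\Pi(u,s)\Pi(t,u)^k\le\Pi(t,s)^k$. Induction on the order of the derivative gives
$$|D^k\Phi_{t\to s}|\le\operatorname{poly}(n')\,\Pi(t,s)^k\Big(1+\max_{l\le n'}\mathcal E_k(l)\Big).$$
The chain rule now yields
$$\mathcal N_k(n)\le\sum_{n'\ge n}\operatorname{poly}(n')\,c^{n'-n}\Big(1+\max_{l\le n'}\mathcal E_k(l)\Big). \tag{9}$$

Cutting off $K$ smoothly at a radius $\varrho\le1$ gives
$$\|\nabla^k(K*\rho)\|_\infty\lesssim\varrho\|\nabla^k\rho\|_\infty+\varrho^{-d}\|\nabla^{k-1}\rho\|_1 .$$
Apply this to each level $l\le n+1$ in its own frame, where its phase-space support has polynomial size. For the levels $l\ge n+2$, use (4) and the distance bound in Lemma 7. We obtain
$$\mathcal E_k(n)\le\operatorname{poly}(n)\Big(\varrho\max_{l\le n+1}\mathcal N_k(l)+\varrho^{-d}\Big). \tag{10}$$

Let $b$ bound the degrees of the polynomials in (9) and (10). Put $a=b+2bd$ and
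$$\mathcal M=\max_{n\le\bar n}(1+n)^{-a}(1+\mathcal E_k(n)).$$
This is finite because $f^{\bar n}$ is smooth. By (9) and (10),
$$1+\mathcal E_k(n)\le C\varrho(1+n)^{a+2b}\mathcal M+C(1+n)^b\varrho^{-d},$$
with $C\ge1$ independent of $\bar n$. The choice $\varrho=(2C)^{-1}(1+n)^{-2b}$ gives $\mathcal M\le\mathcal M/2+C'$. This bounds $\mathcal E_k$, and then (9) bounds $\mathcal N_k$. ∎

**Proof of Theorems 1 and 2.** In cascade A, $G\Lambda^{k+1}\approx V^{43+13k-d}$. So Proposition 8 applies with $k_*=k+1$ when $d\ge13k+44$. In cascade B, $G_n\Lambda_n^{k_*}=V_n^{4-d}L_n^{6+4k_*}\to0$, so it applies with every $k_*$.

On a compact subinterval of $[-5T_0,0)$, only finitely many levels occur. There the $f^{\bar n}$ are uniformly bounded in $C^{k_*}_{x,v}$ and have a common compact support. The equation controls their time derivatives. By Arzelà–Ascoli, a subsequence converges locally in $C^{k_*-1}$ to a nonnegative classical solution $f$ on $[-5T_0,0)$. Its initial value $f_0=f(-5T_0)$ lies in $C_c^k$ in cascade A, and in $C_c^\infty$ in cascade B.

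The intervals $[-T,-\theta T_+]$ of the successive frames cover $[-T_0,0)$. On the $n$th interval only levels $\le n+1$ occur, so $\|\rho\|_\infty+\|E\|_\infty\le\operatorname{poly}(n)$ in frame $n$.

On the same interval, the packets of generation $n$ with $\tau\in[-2T,-T]$ are free. They have mass $\gtrsim\epsilon VT\ge1$ inside a ball of radius $CVT$. This gives $\|\rho\|_\infty\ge1/\operatorname{poly}(n)$ and, by Gauss's law, $\|E\|_\infty\ge1/\operatorname{poly}(n)$. All these bounds pass to the limit.

Put $\Theta_n=\prod_{l<n}\theta_l$. This decays at least exponentially, so in frame $0$,
$$|t|=\Theta_n^{1+o(1)},\qquad\|\rho\|_\infty=\Theta_n^{-2+o(1)},\qquad\|E\|_\infty=\Theta_n^{-2+o(1)}\prod_{l<n}r_l .$$
Always $\prod_{l<n}r_l\ge\Theta_n$, and in cascade B this product is $\Theta_n^{1/2+o(1)}$. These are the stated rates. By uniqueness, the solution launched by $f_0$ has lifespan exactly $5T_0$. ∎

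It remains to construct the two cascades and to prove Lemma 7 for each.

## 6. Cascade A

Here the whole next generation fits inside one aperture, so one channel for each drift velocity is enough.

Since $d\ge2(m+1)$, we can choose $O$ to map $\mathbb Re\oplus\mathbb W$ into its orthogonal complement. There is only one colour. Besides $*$, take one channel for each $w\in\mathcal L_0$, with target $(0,0,w)$ and exit time $-\theta\hat T$. It carries all beams with drift $w$. Note that $\theta\hat T\approx V^5$ is less than $\beta/V$. Thus $N\lesssim V^{135}$, and (H3) holds with release time $-\hat T$.

Define
$$\gamma_j(t)=\zeta(t)e+q_j(0)+\tfrac V{V-1}(\zeta(t)-t)\,Ow_j .$$
Here $|q_j(0)|\le1$, and (H1) is immediate. The vectors $w_j$ are $h$-separated. So the paths are separated by at least $V\beta h-1\ge V^3$ for $t\le-\beta$, and by at least $V\theta\hat Th-1>2$ for $t\le-\theta\hat T$. After time $-\theta\hat T$ only the cargo ball remains. This proves (H2).

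*Proof of Lemma 7 for A.* The required bound is $\epsilon\hat T^{-3}\approx V^{-70}$. Lemma 6(c) handles the fields $E_l^{\rm c}$ with $l\le n$. Their sum converges because each change to a later frame gains a factor $V^{-3}$.

Levels $l>n$ occur only for $t\ge-\theta\hat T$. In its own frame, $\Omega_l$ lies in a ball of radius $C\hat T$ about the origin. In frame $n$ it therefore lies in a ball of radius $Cr\hat T\le V^6$. At these times, by (5), the free regions of level $n$ have $|Px|\gtrsim\beta$. So they are at distance at least $V^7$ from all later levels.

By (4), the resulting fields and gradients, in either direction, are at most $V^{139-7(d-1)}\le V^{-200}$ in frame $n$. This handles all later levels on the free regions of level $n$. Applied to earlier generations, it also handles $E_l^{\rm f}$ on $\Omega_n$ for $l<n$.

It remains to estimate later levels on the balls of level $n$. These balls occur only for $t<t_*$. The only later matter then present consists of free packets of generation $n+1$, all with $|t_+-\tau|\ge\beta$. By (5) and Lemma 5(b), $[E_{n+1}^{\rm f}]\lesssim\epsilon h^m$ on their support, in frame $n+1$. The same bound holds everywhere by the maximum principle, since the field and its gradient are harmonic off the support and vanish at infinity. In frame $n$ this gives $\theta^{-2}\epsilon h^m\approx V^{-115}$.

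Finally, levels $l\ge n+2$ occur only after $t_*$, when $\Omega_n$ consists of free regions. This gives the distance assertion. ∎

## 7. Cascade B

For $C^\infty$ data we need $\Lambda$ to be smaller than every power of $V$, so $r\approx1/V$. One channel can then serve only a region of size $\approx V$ in the next generation. We therefore tile that generation by cubes, and use colours to keep the channels of neighbouring cubes apart. At their starting time the channels are gathered into one bundle, which fits into the preceding cargo channel.

### Construction

Decompose orthogonally
$$\mathbb R^d=X\oplus Y,\qquad X=X_0\oplus\dots\oplus X_{68},\qquad X_0=\mathbb Re\oplus\mathbb Re'\oplus\mathbb W,$$
where $e'$ is a unit vector and every block has dimension $402$. Use an orthonormal basis adapted to this decomposition, and write $x^{(a)}$ for the component in $X_a$. Let $O$ fix $Y$ and permute the blocks cyclically, with $OX_a=X_{a+1}$ and $OX_{68}=X_0$.

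For $b\in X$ put $\tau_b=\zeta^{-1}(b\cdot e)$. Let $\mathcal Q$ be the set of lattice points $b\in V\mathbb Z^{\dim X}$ with
$$Pb=0,\qquad|b|\le V^{67},\qquad|b^{(a)}|\le V^{68-a}\ \text{ for all }a,\qquad-5T+\beta/2\le\tau_b\le0 .$$
In particular $b^{(68)}=0$.

Put $M=\lceil L^4D\rceil$. Since $\dim X=27738$, we have $M^{\dim X}\le V$. So we can give each residue class of $b/V$ modulo $M$ its own colour $c(b)$.

Besides $*$, generation $n$ has one channel $j=(b,w)$ for each $b\in\mathcal Q_+$ and each $w$ in the lattice $\mathcal L_{c(b)}$ of generation $n+1$. Its target is $(\tau_b,b,w)$, and its exit time is
$$t_j^-=\theta(\tau_b-\beta_+/2)\ge t_* .$$
Thus $N\le V^{70\dim X}\le V^{2\cdot10^6}$. Choose $D$-separated points $o_j\in Y$ with $|o_j|\le V$, which is possible because $\dim Y$ is large. Define
$$
\begin{aligned}
\gamma_*(t)&=\zeta(t)e+\lambda(t/T+3)\,q_*(t),\\
\gamma_j(t)&=\zeta(t)e+\lambda(t/T+3)\,q_j(t)+\big(1-\lambda(t/T+2)\big)\big(o_j+\varpi(t)e'\big),\\
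\varpi(t)&=LV+V^2\lambda\big((t+5T)/\beta-1\big).
\end{aligned}
$$

*Verification of (H1).* Each $q_j$ takes values in $X_1\oplus\dots\oplus X_{68}$. On $[-5T,0]$ it satisfies $|q_j|\lesssim VT$ and $|\dot q_j|\lesssim V$. The cutoffs $\lambda(t/T+3)$ and $\lambda(t/T+2)$ vary only where $\dot\zeta=V$. Also $|\dot\varpi|\le1$, and $\ddot\varpi$ has total variation $\lesssim V^2\beta^{-2}\le V/T$. These facts give (H1).

On $[-5T,0]$ we also have, for every channel,
$$|\gamma_j|\le V^{67},\qquad|\gamma_j^{(a)}|\le V^{68-a}. \tag{11}$$
Indeed $|\gamma_j|\lesssim VT=V^{66}$, and for $a\ge2$ we have $|\gamma_j^{(a)}|\le r|b_j^{(a-1)}|\le rV_+^{69-a}$.

*Verification of (H3).* Given a packet $(i,\tau)$, round each $X$-coordinate of $\gamma_i(\tau)$ toward zero to a multiple of $V$. The resulting point $b$ has $|\gamma_i(\tau)-b|\lesssim V$ and $|\tau-\tau_b|\le V$. By (11), $b\in\mathcal Q$.

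Give the packet the colour $c(b)$, and let $(b,w)$ be the carrier of its beam with drift $w$. Then (H3) holds with release time $\tau_b-\beta/2$.

*Verification of (H2).* Let $j=(b,w)$ and $t\le t_j^-$. We claim that
$$|\gamma_j-\gamma_i|\ge D\ \ (i\ne j,*),\qquad|\gamma_j-\gamma_*|\ge LV,\qquad|\gamma_j-\gamma_*|\ge V^2\ \text{ if }t\ge-5T+2\beta .$$
These bounds imply (H2). For $t\le-2T$ they follow from the offsets $o_j$ and $\varpi$.

For $t\ge-2T$ and $i=(\tilde b,\tilde w)$, the distance is at least $r$ times the length of
$$(b-\tilde b)+\big((t_+-\tau_b)w-(t_+-\tau_{\tilde b})\tilde w\big).$$
The two summands are orthogonal. If $|b-\tilde b|\ge V_+M_+$, the first summand suffices. Otherwise either $b=\tilde b$ or the colours differ, so $|w-\tilde w|\ge V_+^{-2}$. Also $|\tau_b-\tau_{\tilde b}|\le V_+^2$ and $|t_+-\tau_b|\ge\beta_+/2$. The second summand then has length $\gtrsim V^{38}$.

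For $i=*$, the two target lines differ by at least $\beta_+/4$ in their $\mathbb W$-components, in frame $n+1$. This proves the claim.

### Proof of Lemma 7 for B

The required bound is $\epsilon\hat T^{-3}\approx V^{-255}$. Later levels occur only for $t\ge t_*$, and we first locate them.

In its own frame, $\Omega_l(t)$ lies in the box $\{|x^{(a)}|\le V^{98-a}\text{ for all }a\}$. This follows from (11) and $\kappa T\le V^{24}$. The change of frame maps this box into the box of the preceding generation, and into $\{|Px|\le V^{30}\}$ there, because $Px=rPOx_+^{(68)}$. Consequently
$$|Px|\le V^{30}\ \text{ on }\Omega_l\ (l\ge n+1),\qquad|Px_+|\le V_+^{30}\ \text{ on }\Omega_l\ (l\ge n+2). \tag{12}$$
Moreover,
$$x_+\cdot e_0\ge-\beta_+\quad\text{on }\Omega_l\ (l\ge n+1). \tag{13}$$
For $l\ge n+2$ this follows from (12), and for the balls of level $n+1$ it follows from (H1). For the free regions of level $n+1$, use $t_+-\tau\ge-\beta_+/2-V_+$ and $0<v_+\cdot e_0\le1.6$.

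Now let $t\ge t_*$ and $x\in\Omega_n(t)$. There are three cases.

1. *$x\in R_{j,\tau}(t)$ and $|t-\tau|\ge V^{36}$.* Then $|Px|\ge V^{35}$, by (5).
2. *$x\in R_{j,\tau}(t)$ and $|t-\tau|<V^{36}$.* Then $j\ne*$ and $-T\le\tau\le t_j-\beta$. Hence $r\,x_+\cdot e_0=V(\tau-t_j)\,w_j\cdot e_0+O(1)\le-V\beta/3$. In particular $x_+\cdot e_0\le-2\beta_+$.
3. *$x\in B_j(t)$ and $t<t_j^-$.* Then $j\ne*$, and $x_+\cdot e_0\le-\beta_+/4+1/r\le-\beta_+/5$.

Compare these cases with (12) and (13). In frame $n$, the free regions of level $n$ are at distance at least $V^3$ from all later levels. The balls of level $n$ are at distance at least $V^3$ from all levels $l\ge n+2$. This proves the distance assertion.

The mass in (4) is at most $V^{2d}$. So the interactions across these distances, in either direction, are $\lesssim V^{2d-3(d-1)}=V^{3-d}$ in frame $n$. As in cascade A, applying this to earlier generations also handles $E_l^{\rm f}$ on $\Omega_n$ for $l<n$.

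Lemma 6(c) handles $E_l^{\rm c}$ for $l\le n+1$, since passing from frame $n+1$ to frame $n$ costs at most $V^5$.

The only term left is $E_{n+1}^{\rm f}$ on the balls of level $n$. There $|Px_+|\ge\beta_+/5$ by case 3, so Lemma 5(b) bounds this term by $V^{-400}$ in frame $n$. ∎

This completes the proofs of Theorems 1 and 2.
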